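\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\OC}{\mathcal{O}\mathbb{C}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\DdR}{D_{\mathrm{dR}}}
\newcommand{\sss}{\mathrm{ss}}
\DeclareMathOperator{\Hom}{Hom}
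\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\length}{length}

\title{Crystalline local systems of bounded rank and their geometric monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth proper scheme over the ring of integers of a finite extension $K$ of $\Q_p$, and let $U\subset X$ be the complement of a relative strict normal crossings divisor. We prove that, up to twist, $U_K$ carries only finitely many geometrically irreducible log-crystalline $\overline{\Q}_p$-local systems of a given rank, and that their number is bounded in terms of the special fiber. This $p$-adic analogue of Deligne's finiteness theorem was obtained by Krishnamoorthy--Yang--Zuo for unramified $K$, within the framework of Fontaine--Laffaille theory. We remove the restrictions on ramification, weights, coefficients and residual representation. The main step is to show that a de Rham local system is geometrically semisimple (resp.\ irreducible) exactly when its connection is.
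\end{abstract}

\tableofcontents

\section{Introduction}

Let $U$ be a smooth connected complex variety. In \cite{Del-fin}, Deligne proved that only finitely many $\Q$-local systems of a given rank on $U$ underlie a polarizable integral variation of Hodge structure. An arithmetic version was found by Litt (\cite{Litt}). For a curve over a finitely generated field and a fixed finite extension of $\Q_\ell$, he shows that only finitely many semisimple representations of the geometric fundamental group of a given rank are arithmetic.

Over a finite extension $K$ of $\Q_p$ the latter statement is false (see \S\ref{sec-bad}). Here the role of variations of Hodge structure is played by crystalline local systems, and one is led to ask whether Deligne's theorem holds for them. This problem was taken up by Krishnamoorthy--Yang--Zuo, who treat log-crystalline $\Z_{p^f}$-local systems for fixed $f$ when $K$ is unramified. In \cite{KYZ1} they prove finiteness up to twist for those whose residual representation is geometrically absolutely irreducible. In \cite{KYZ2} they only assume irreducibility in characteristic zero, with Hodge--Tate weights in the Fontaine--Laffaille range. Both papers work with Fontaine--Faltings modules (\cite{Fal-cris}) and the Higgs--de Rham flow (\cite{LSZ}), which need an unramified base and weights that are small compared to $p$.

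The aim of this paper is to prove the finiteness theorem without these restrictions. Let $k$ be the residue field of $K$. By a \emph{good pair} $(X,D)$ we mean a smooth proper $\cO_K$-scheme $X$ with geometrically connected fibers, together with a relative strict normal crossings divisor $D$, which may be empty. We put $U=X\setminus D$. Log-crystalline local systems on $U_K$ are defined in \S\ref{sec-cris}; for $D=\emptyset$ they are the crystalline local systems of Faltings.

\begin{thm}[Theorem \ref{main}]\label{intro-main}
Let $p$ be any prime, $K/\Q_p$ any finite extension, $(X,D)$ a good pair over $\cO_K$ and $r\geq 1$. Consider the $\overline{\Q}_p$-local systems of rank $r$ on $U_K$ which become log-crystalline over some finite extension of $K$.
\begin{enumerate}
\item Up to twist by characters of $G_K$, only finitely many of them are geometrically irreducible.
\item The semisimplifications of their restrictions to $\pi_1(U_{\Kb})$ fall into finitely many isomorphism classes.
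\end{enumerate}
Both numbers are bounded by a constant which depends only on $r$ and $(X_k,D_k)$.
\end{thm}

The idea of reducing to the finiteness of $F$-isocrystals on the special fiber, which comes from the Langlands correspondence (\cite{Abe}, \cite{AE}), is due to Krishnamoorthy--Yang--Zuo, as is the use of the associated Higgs bundle. The difficulty is that only \emph{irreducible} isocrystals satisfy a finiteness theorem. A subobject of the isocrystal of $\LL$ has no evident reason to come from a subobject of $\LL$. Indeed, over a point there are irreducible crystalline representations with reducible Frobenius module. We show that this phenomenon is absent in the geometric direction, for all de Rham local systems.

\begin{thm}[Theorem \ref{comparison}]\label{intro-comp}
Let $S$ be a smooth geometrically connected variety over $K$, let $\LL$ be a de Rham $\overline{\Q}_p$-local system on $S$, and let $M(\LL)$ be the associated algebraic connection on $S_{\Kb}$. Then $\LL$ is geometrically semisimple (resp.\ irreducible) if and only if $M(\LL)$ is semisimple (resp.\ irreducible). In the semisimple case, the geometric monodromy group of $\LL$ and the differential Galois group of $M(\LL)$ become isomorphic over $\BdR$.
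\end{thm}

The proof reduces to curves, where we pass to the universal pro-Kummer \'etale covering. There the Hodge--Tate comparison turns a subconnection into a subbundle of a trivial bundle. The determinant of this subbundle is trivial as well, and all global functions on the covering are constant, so the subbundle is constant. The triviality of degree zero line bundles on such coverings is due to Deninger--Werner and Heuer (\cite{DW}, \cite{Heu}). Related arguments give the semistability of bundles which come from representations (\cite{Fal-simp}, \cite{Wur}).

As a consequence, a crystalline local system over a \emph{local} field behaves in several respects as if it came from geometry.

\begin{cor}[Corollary \ref{consequences}]
Let $\LL$ be log-crystalline on $U_K$. The characteristic polynomials of the crystalline Frobenius at the closed points of $U_k$ determine the semisimplification of $\LL$ as a representation of $\pi_1(U_{\Kb})$. If $\LL$ is geometrically irreducible, then the quotients of its Frobenius eigenvalues at any closed point are Weil numbers of weight $0$, and its Hodge--Tate weights are consecutive integers.
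\end{cor}

In \S\ref{sec-prel} we collect the results that we use. Log-crystalline local systems are discussed in \S\ref{sec-cris}, and \S\ref{sec-higgs} contains the argument on curves. The theorems above are proved in \S\ref{sec-main}.

\section{Preliminaries}\label{sec-prel}

\subsection{Notation}
Throughout, $K$ is a finite extension of $\Q_p$ with residue field $k$ of cardinality $q$, and $K_0=W(k)[1/p]$. We fix an algebraic closure $\Kb$, with Galois group $G_K$ and completion $C$. We regard $\Kb$ as a subfield of $\BdR$.

We also use $\Kb$ as the field of coefficients. A \emph{variety} is a smooth separated geometrically connected scheme of finite type. A \emph{local system} $\LL$ on a $K$-variety $S$ is a continuous representation of $\pi_1(S)$ on a finite-dimensional $E$-vector space, where $E\subset\Kb$ is a finite extension of $\Q_p$ which we allow ourselves to enlarge. We write
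\[
V(\LL)=\LL\otimes_E\Kb,\qquad\text{viewed as a representation of }\pi_1(S_{\Kb}).
\]
We call $\LL$ geometrically irreducible (resp.\ semisimple) if $V(\LL)$ is so. Semisimplifications are denoted by $(-)^{\sss}$. All connections are integrable.

\subsection{Preliminaries on de Rham local systems}
The following is due to Liu--Zhu and Diao--Lan--Liu--Zhu; see \cite[Thm.\ 1.5 and Thm.\ 3.9]{LZ} and \cite[Thm.\ 1.1 and \S4.1]{DLLZ-RH}.

\begin{thm}\label{RH}
Let $S$ be a $K$-variety.
\begin{enumerate}
\item A $\Q_p$-local system on $S$ is de Rham as soon as its stalk at one closed point is. In particular, de Rham local systems are stable under subquotients, duals, tensor products and pullback.
\item There is an exact tensor functor $\DdR$ from de Rham $\Q_p$-local systems to algebraic vector bundles on $S$ with a regular singular connection and a Griffiths transverse filtration by subbundles. It commutes with pullback and with finite extensions of $K$, and over a point it is Fontaine's functor.
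\item We have $\dim_{\Q_p}H^0(S_{\Kb},\LL)=\dim_K H^0_{\mathrm{dR}}(S,\DdR(\LL))$.
\end{enumerate}
\end{thm}

A local system $\LL$ with coefficients in $E$ is called de Rham if the underlying $\Q_p$-local system is. We then set
\[
M(\LL)=\DdR(\LL)\otimes_{K\otimes_{\Q_p}E}\Kb,
\]
where $K\otimes_{\Q_p}E\to\Kb$ is the multiplication map. This is a direct summand of $\DdR(\LL)\otimes_K\Kb$, and it does not change when $E$ is enlarged. Thus $M$ is an exact tensor functor to regular singular connections on $S_{\Kb}$. Taking a point $x\in S(\Kb)$ as base point, Fontaine's comparison isomorphism gives an isomorphism
\begin{equation}\label{cx}
c_x:V(\LL)\otimes_{\Kb}\BdR\xrightarrow{\ \cong\ }M(\LL)_x\otimes_{\Kb}\BdR,
\end{equation}
which is functorial and compatible with tensor products. In particular $M$ preserves ranks.

\begin{lem}\label{invariants}
The map $c_x$ identifies $V(\LL)^{\pi_1(S_{\Kb})}\otimes\BdR$ with $H^0_{\mathrm{dR}}(S_{\Kb},M(\LL))\otimes\BdR$. Hence, for de Rham local systems $\LL$ and $\LL'$, there are isomorphisms
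\[
\Hom_{\pi_1(S_{\Kb})}(V(\LL),V(\LL'))\otimes_{\Kb}\BdR\cong\Hom_{\nabla}(M(\LL),M(\LL'))\otimes_{\Kb}\BdR,
\]
compatible with composition.
\end{lem}
\begin{proof}
The invariants of $\pi_1(S_{\Kb})$ form a local system $\LL_0\subset\LL$ which is pulled back from a de Rham representation of $G_K$. So $\DdR(\LL_0)$ is a trivial connection. By Theorem \ref{RH}(3) it contains all horizontal sections of $\DdR(\LL)$. The same then holds for $M(\LL_0)\subset M(\LL)$, and the first claim follows from the functoriality of $c_x$. For the second claim, apply the first to $\LL^\vee\otimes\LL'$.
\end{proof}

\subsection{Preliminaries on the pro-Kummer \'etale site}\label{sec-proket}
Let $Y$ be a smooth projective geometrically connected curve over $K$ and $Z\subset Y$ a reduced divisor. We work on the pro-Kummer \'etale site of the adic space $Y_C$, with the log structure given by $Z$ (see \cite{DLLZ-found}). We denote its completed structure sheaves by $\hO^+\subset\hO$, and we trivialize Tate twists.

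Let $\tY$ be the inverse limit of the connected pointed finite Kummer \'etale Galois coverings of $Y_C$. Its Galois group is $\Pi=\pi_1((Y\setminus Z)_{\Kb})$. A local system $\LL$ on $Y\setminus Z$ extends to the Kummer \'etale site. It defines a finite locally free $\hO$-module $\cL=\LL\otimes_E\hO$, and there is a $\Pi$-equivariant identification
\begin{equation}\label{trivialization}
\cL|_{\tY}=V(\LL)_C\otimes_C\hO|_{\tY}.
\end{equation}

We will use the following four results.
\begin{enumerate}
\item[(a)] For every connected finite Kummer \'etale covering $Y'\to Y_C$, the map $\cO_C/p\to H^0(Y',\cO^+/p)$ is an almost isomorphism. This is the primitive comparison theorem \cite[Thm.\ 6.2.1]{DLLZ-found} in degree $0$.

\item[(b)] If $A$ is a line bundle of degree $0$ on $Y_C$, then $A\otimes\hO$ is trivial on the universal pro-finite \'etale covering of $Y_C$, and hence on $\tY$. This is the characterization of pro-finite \'etale line bundles as the topologically torsion ones in \cite[\S3]{Heu}, which builds on \cite{DW}. It applies because every point of an abelian variety over $C=\mathbb{C}_p$ is topologically torsion.

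\item[(c)] The $\hO$-algebra $\OC=\gr^0\cO\mathbb{B}_{\mathrm{dR},\log}$ carries an $\hO$-linear derivation $\Theta:\OC\to\OC\otimes\Omega^1_Y(\log Z)$. Locally we have $\OC\cong\hO[T]$ and $\Theta=\frac{d}{dT}\otimes\eta$, where $\eta$ is a generator of $\Omega^1_Y(\log Z)$. See \cite[\S2.3 and \S2.4]{DLLZ-RH}.

\item[(d)] Let $\LL$ be de Rham, with unipotent geometric monodromy at the points of $Z$. Then $M(\LL)$ extends to a vector bundle $\overline{M}$ on $Y_{\Kb}$ with a logarithmic connection whose residues are nilpotent. The filtration extends to a Griffiths transverse filtration by subbundles. If $(H,\theta)=(\gr\overline{M},\gr\nabla)_C$ is the associated logarithmic Higgs bundle, there is an isomorphism
\[
(\cL\otimes_{\hO}\OC,\ 1\otimes\Theta)\cong(H\otimes_{\cO}\OC,\ \theta\otimes1+1\otimes\Theta).
\]
For $\Q_p$-coefficients this is the degree $0$ part of the filtered de Rham comparison; see \cite[Thm.\ 3.2.7, Thm.\ 3.2.12 and \S3.4]{DLLZ-RH}. In general one takes the direct summand given by the multiplication map $E\otimes_{\Q_p}C\to C$.
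\end{enumerate}

\subsection{Preliminaries on $F$-isocrystals}
Let $(X,D)$ be a good pair. We denote by $\Isoc(X_k,D_k)$ the category of overconvergent $F$-isocrystals on $U_k$ with coefficients in $\Kb$, in the sense of \cite{Abe}, which have unipotent monodromy along $D_k$. An object is given by an overconvergent isocrystal over $K_0$ with a $K_0$-linear action of a finite extension $E\subset\Kb$ of $K_0$ and an $E$-linear $q$-Frobenius structure. Unipotence passes to subquotients, so this is an abelian category whose objects have finite length. A \emph{constant twist} of an object is obtained by multiplying its Frobenius by an element of $\Kb^\times$.

The next theorem rests on Abe's Langlands correspondence. Part (1) is the crystalline form of a theorem of Deligne (\cite{EK}), in the special case of tame ramification.

\begin{thm}\label{abe}
\begin{enumerate}
\item For each $r\geq1$, the irreducible objects of rank $r$ in $\Isoc(X_k,D_k)$ form a finite number $N_r$ of classes under constant twists \textup{(\cite[Cor.\ 4.3]{AE})}.
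\item An irreducible object has a constant twist whose Frobenius eigenvalues at all closed points are Weil numbers of weight $0$ \textup{(\cite{Abe}, \cite{AE})}.
\item The semisimplification of an object is determined by its Frobenius characteristic polynomials at the closed points of $U_k$ \textup{(\cite[\S A.4]{Abe}, together with (2))}.
\end{enumerate}
\end{thm}

\begin{constr}\label{realization}
By \cite[Thm.\ 6.4.5]{Ked-ss}, an object $\cE\in\Isoc(X_k,D_k)$ extends functorially to a convergent log-isocrystal on $(X_k,D_k)$ with nilpotent residues. We evaluate this extension on the $p$-adic completion of $(X,D)$. By rigid GAGA we obtain an algebraic logarithmic connection on $X_K$ with an action of $K\otimes_{K_0}E$. Restricting to $U_K$ and extending scalars along the multiplication map $K\otimes_{K_0}E\to\Kb$ gives a connection $\rho(\cE)$ on $U_{\Kb}$.

The functor $\rho$ preserves ranks. It is exact, as exactness of a complex of connections can be tested on the generic fiber $\widehat{U}_K$ of the $p$-adic completion of $U$. Since $\rho$ does not use the Frobenius, it takes isomorphic values on constant twists.
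\end{constr}

\section{Log-crystalline local systems}\label{sec-cris}

Let $(X,D)$ be a good pair, and let $\LL$ be a local system on $U_K$ with coefficients in $E\supset K_0$. Assume that its restriction to $\widehat{U}_K$ is crystalline in the sense of Faltings (\cite{Fal-cris}, see also \cite[\S2]{GR}). Then $\LL$ is de Rham, by Theorem \ref{RH}(1). The associated convergent $F$-isocrystal on $U_k$ has an action of $E$. We let $D_{\mathrm{cris}}(\LL)$ be the summand on which the two actions of $K_0$ agree, equipped with its $q$-Frobenius.

\begin{defn}\label{def-logcris}
We call $\LL$ \emph{log-crystalline} if it is crystalline on $\widehat{U}_K$ and the following conditions hold.
\begin{itemize}
\item $D_{\mathrm{cris}}(\LL)$ comes from an object $\cE(\LL)\in\Isoc(X_k,D_k)$. By the full faithfulness theorem of \cite{Ked-ff}, this object is unique.
\item The connections $\rho(\cE(\LL))$ and $M(\LL)$ are isomorphic.
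\end{itemize}
We call $\LL$ \emph{potentially log-crystalline} if it becomes log-crystalline after a finite extension of $K$.
\end{defn}

\begin{rmk}
For $D=\emptyset$ both conditions are automatic. Indeed, convergent isocrystals on a proper variety are overconvergent, and the value of the isocrystal of $\LL$ on the generic fiber is $\DdR(\LL)$.

For general $D$, the conditions record what we need from Faltings' logarithmic theory \cite{Fal-cris}. There $\LL$ is associated with a filtered log $F$-isocrystal, whose residues are nilpotent because of the Frobenius structure, and whose underlying logarithmic connection extends $\DdR(\LL)$. So the definition includes the local systems attached to logarithmic Fontaine--Faltings modules, which are the ones studied in \cite{KYZ1} and \cite{KYZ2}.
\end{rmk}

Being log-crystalline is preserved by finite extensions of $K$. The next lemma will allow us to treat potentially log-crystalline local systems without changing the special fiber.

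\begin{lem}\label{totally-ramified}
Let $\LL_1,\dots,\LL_m$ be potentially log-crystalline. Then there is a finite totally ramified extension of $K$ over which all of them are log-crystalline.
\end{lem}
\begin{proof}
We first show that $\LL$ is log-crystalline if it becomes so over a finite unramified extension $K'/K$, with residue field $k'$. Being crystalline is an \'etale local condition on the formal scheme $\widehat{U}$, and $D_{\mathrm{cris}}$ commutes with \'etale pullback. So $\LL$ is crystalline on $\widehat{U}_K$, and $D_{\mathrm{cris}}(\LL)$ is a direct summand of the pushforward of $D_{\mathrm{cris}}(\LL_{K'})$ along $U_{k'}\to U_k$. As $X_{k'}\to X_k$ is finite \'etale, this pushforward comes from $\Isoc(X_k,D_k)$. By \cite{Ked-ff}, so does the projector onto $D_{\mathrm{cris}}(\LL)$. This gives the first condition of Definition \ref{def-logcris}. The second one concerns connections on $U_{\Kb}$, and is the same for $K$ and $K'$.

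Now choose a finite Galois extension $K'/K$ over which all $\LL_i$ are log-crystalline. The surjection $\Gal(K'K^{\mathrm{ur}}/K)\to\Gal(K^{\mathrm{ur}}/K)\cong\widehat{\Z}$ has a continuous section. The fixed field $K''$ of its image is finite and totally ramified over $K$, and $K''K^{\mathrm{ur}}=K'K^{\mathrm{ur}}$. Thus $K'K''/K''$ is unramified, and the $\LL_i$ are log-crystalline over $K''$ by the first step.
\end{proof}

\section{The Higgs bundle of a de Rham local system}\label{sec-higgs}

In this section we keep the notation of \S\ref{sec-proket}. We fix a de Rham local system $\LL$ on the curve $Y\setminus Z$, with unipotent geometric monodromy at $Z$, and write $V=V(\LL)$ and $M=M(\LL)$.

\subsection{Higgs subbundles on the universal covering}

\begin{lem}\label{constants}
We have $\Gamma(\tY,\hO)=C$. Consequently $\Gamma(\tY,\cL)=V_C$ as a representation of $\Pi$.
\end{lem}
\begin{proof}
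The ring $R=\Gamma(\tY,\hO^+)$ is $p$-torsion free and $p$-adically complete, and $\Gamma(\tY,\hO)=R[1/p]$ by quasi-compactness. The quotient $R/p$ embeds into $\Gamma(\tY,\cO^+/p)$, which is the colimit of the groups $H^0(Y',\cO^+/p)$ from (a). Hence the cokernel of $\cO_C/p\to R/p$ is killed by $p^{1/2}$. In other words, every $f\in R$ can be written as
\[
f=p^{-1/2}c+p^{1/2}f',\qquad c\in\cO_C,\quad f'\in R.
\]
Iterating this and using completeness, we get $f\in p^{-1/2}\cO_C$. The second claim follows from \eqref{trivialization}.
\end{proof}

\begin{constr}\label{functorV}
Let $(N,\theta)$ be a logarithmic Higgs bundle on $Y_C$ with nilpotent Higgs field. We define the $\hO$-module
\[
\VV(N)=\ker\bigl(\theta\otimes1+1\otimes\Theta:\ N\otimes\OC\to N\otimes\OC\otimes\Omega^1_Y(\log Z)\bigr).
\]
In the local description (c), write $\theta=\theta_0\otimes\eta$. Then $\VV(N)$ consists of the polynomials $n(T)$ with coefficients in $N\otimes\hO$ which satisfy $n'=-\theta_0n$. Since $\theta_0$ is nilpotent, these are exactly the polynomials $\exp(-T\theta_0)n_0$ with $n_0\in N\otimes\hO$.

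So evaluation at $T=0$ locally identifies $\VV(N)$ with $N\otimes\hO$, functorially in $N$ and compatibly with tensor products. It follows that $\VV$ is an exact tensor functor to finite locally free $\hO$-modules which preserves ranks. If $\theta=0$, then $\VV(N)=N\otimes\hO$ globally. Finally, (d) gives
\[
\VV(H)\cong\cL.
\]
\end{constr}

The following proposition is the heart of the paper.

\begin{prop}\label{key}
Let $N\subset H$ be a $\theta$-stable coherent subsheaf of rank $s\geq1$ with $\deg N\geq0$. Then $N$ is a subbundle of degree $0$, and
\[
W(N):=\Gamma(\tY,\VV(N))\subset V_C
\]
is a $\Pi$-stable subspace of dimension $s$.
\end{prop}
\begin{proof}
The saturation of $N$ is again $\theta$-stable, and its degree is strictly larger unless it equals $N$. So it is enough to treat the case where $N$ is a subbundle. Then $\VV(N)\subset\cL$ is locally a direct summand of rank $s$. The Higgs field of $\det N$ is the trace of a nilpotent operator, so it vanishes. We therefore obtain a locally split injection
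\[
\iota:\det N\otimes\hO=\textstyle\bigwedge^s\VV(N)\longrightarrow\bigwedge^s\cL.
\]

Put $m=\deg N\geq 0$, choose a point $y\in Y(C)$ outside $Z$, and let $A=(\det N)(-my)$. The inclusion $A\subset\det N$ induces a map $j:A\otimes\hO\to\det N\otimes\hO$. As $A$ has degree $0$, by (b) the module $A\otimes\hO$ has a generator $e$ over $\tY$. By Lemma \ref{constants}, the section
\[
w=\iota(j(e))\in\Gamma(\tY,\textstyle\bigwedge^s\cL)=\bigwedge^sV_C
\]
is a constant vector. It is nonzero, since $j$ is an isomorphism away from $y$.

Choose a linear form $\lambda$ on $\bigwedge^sV_C$ with $\lambda(w)=1$. Then $\lambda\circ\iota\circ j$ sends $e$ to $1$. Over $\tY$, the map $j$ is thus a split injection between invertible modules, hence an isomorphism. But near $y$ it is given by the $m$-th power of a local parameter, which vanishes at the points of $\tY$ above $y$ if $m>0$. We conclude that $m=0$.

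We have now shown that $\bigwedge^s\VV(N)|_{\tY}$ is generated by $w$. In particular $w$ satisfies the Pl\"ucker relations, so it spans $\bigwedge^sW$ for a subspace $W\subset V_C$ of dimension $s$. A subbundle is determined by its Pl\"ucker line. Hence $\VV(N)|_{\tY}=W\otimes_C\hO$, and Lemma \ref{constants} gives $W(N)=W$. This space is $\Pi$-stable because $\VV(N)$ is a subsheaf of $\cL$ defined on $Y_C$.
\end{proof}

\subsection{Subconnections}

\begin{cor}\label{length}
The length of the connection $M$ is at most the length of the $\Pi$-representation $V$.
\end{cor}
\begin{proof}
Let $M'\subset M$ be a nonzero subconnection, and let $\overline{M}'\subset\overline{M}$ be the unique subbundle extending it. It is stable under the logarithmic connection, and its residues are nilpotent. The degree of a logarithmic connection is minus the sum of the traces of its residues, so $\deg\overline{M}'=0$.

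Give $\overline{M}'$ the induced filtration. Then $N=(\gr\overline{M}')_C$ is a $\theta$-stable subsheaf of $H$ with the same rank and degree as $\overline{M}'$. By Proposition \ref{key}, $W(N)\subset V_C$ is a subrepresentation whose dimension is the rank of $M'$.

The assignment $M'\mapsto W(N)$ respects inclusions. So a strictly increasing chain of subconnections of $M$ gives a strictly increasing chain of subrepresentations of $V_C$. As $\Kb$ is algebraically closed, $V$ and $V_C$ have the same length.
\end{proof}

\section{Geometric monodromy and $F$-isocrystals}\label{sec-main}

\subsection{The finiteness theorem}
We can now state the main result in its precise form. Its proof uses Theorem \ref{comparison} and Corollary \ref{ss}, which are established in \S\ref{sec-compare} and do not depend on the present subsection. Recall that the numbers $N_r$ from Theorem \ref{abe} depend only on $r$ and $(X_k,D_k)$.

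\begin{thm}\label{main}
Let $(X,D)$ be a good pair over $\cO_K$, and let $\LL$ run through the potentially log-crystalline local systems of rank $r$ on $U_K$.
\begin{enumerate}
\item Up to twist by characters of $G_K$, at most $N_r$ of them are geometrically irreducible.
\item The number of isomorphism classes of the representations $V(\LL)^{\sss}$ is at most the coefficient of $t^r$ in $\prod_{s=1}^r(1-t^s)^{-N_s}$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that $V(\LL)$ and $V(\LL')$ are irreducible and isomorphic. By Schur's lemma, $\Hom_{\pi_1(U_{\Kb})}(\LL,\LL')$ is a character $\chi$ of $G_K$, and evaluation gives $\LL\otimes\chi\cong\LL'$. So both parts are bounds for a number of isomorphism classes of representations of $\pi_1(U_{\Kb})$.

It suffices to prove these bounds for every finite collection of local systems. A totally ramified extension of $K$ changes neither $V(\LL)$ nor $(X_k,D_k)$. By Lemma \ref{totally-ramified}, we may therefore assume that all members of the collection are log-crystalline.

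Let $\cE_1,\dots,\cE_m$ be the Jordan--H\"older factors of $\cE(\LL)$, and let $\tau(\LL)$ be the multiset of their classes under constant twists. Since $\rho$ is exact, we have
\begin{equation}\label{constituents}
M(\LL)^{\sss}\cong\bigoplus_{i=1}^m\rho(\cE_i)^{\sss}.
\end{equation}
The right hand side depends only on $\tau(\LL)$. By Corollary \ref{ss}, it follows that $\tau(\LL)$ determines $V(\LL)^{\sss}$. The number of multisets of total rank $r$ is the coefficient in (2), which proves this part.

If $\LL$ is geometrically irreducible, then $M(\LL)\cong\rho(\cE(\LL))$ is irreducible by Theorem \ref{comparison}. As $\rho$ is exact and preserves ranks, $\cE(\LL)$ is irreducible too. So $\tau(\LL)$ consists of a single class of rank $r$, for which there are $N_r$ possibilities. This proves (1).
\end{proof}

\begin{rmk}
There are only finitely many curves of genus $g$ over $k$ with a reduced divisor of degree $n$. For curves, the bounds can therefore be chosen to depend only on $q$, $g$, $n$ and $r$.
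\end{rmk}

We also obtain the integral statement, which is the form considered in \cite{KYZ1} and \cite{KYZ2}.

\begin{cor}
Fix a finite extension $E/\Q_p$. Up to conjugation and twist by characters $G_K\to\cO_E^\times$, there are only finitely many continuous representations $\pi_1(U_K)\to\GL_r(\cO_E)$ which, after inverting $p$, are geometrically irreducible and potentially log-crystalline.
\end{cor}
\begin{proof}
If $\LL$ and $\LL'$ have coefficients in $E$, the character $\chi$ in the proof above takes values in $\cO_E^\times$. So there are finitely many possibilities after inverting $p$. An irreducible representation of a compact group over $E$ has only finitely many stable lattices up to homothety.
\end{proof}

\begin{cor}\label{consequences}
Let $\LL$ and $\LL'$ be log-crystalline local systems on $U_K$.
\begin{enumerate}
\item If $\cE(\LL)$ and $\cE(\LL')$ have the same Frobenius characteristic polynomial at every closed point of $U_k$, then $V(\LL)^{\sss}\cong V(\LL')^{\sss}$.
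\item If $\LL$ is geometrically irreducible, then at every closed point of $U_k$ the quotient of any two Frobenius eigenvalues of $\cE(\LL)$ is a Weil number of weight $0$.
\item If $\LL$ is geometrically irreducible, the integers $i$ with $\gr^iM(\LL)\neq0$ are consecutive.
\end{enumerate}
\end{cor}
\begin{proof}
In (1), Theorem \ref{abe}(3) gives $\tau(\LL)=\tau(\LL')$, and we conclude by \eqref{constituents} and Corollary \ref{ss}. In (2), we have seen that $\cE(\LL)$ is irreducible, so Theorem \ref{abe}(2) applies. For (3), suppose that $\gr^iM(\LL)=0$. Then $\Fil^{i+1}=\Fil^i$ is horizontal by Griffiths transversality. Since $M(\LL)$ is irreducible, it is either zero or all of $M(\LL)$.
\end{proof}

The proof of (3) works for any geometrically irreducible de Rham local system. To treat the Hodge--Tate weights attached to the other embeddings of the coefficient field, one applies it to the conjugates of $\LL$.

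\subsection{Comparing \'etale monodromy with de Rham monodromy}\label{sec-compare}
Here $S$ is an arbitrary $K$-variety, and no model over $\cO_K$ is needed. We fix an abstract isomorphism $\Kb\cong\mathbb{C}$. By the Riemann--Hilbert correspondence (\cite{Del-eq}), a regular singular connection on $S_{\Kb}$ is semisimple if and only if its monodromy representation of $\pi_1(S(\mathbb{C}))$ is. We will also use that, in characteristic $0$, a finite-dimensional representation is semisimple if and only if its restriction to a subgroup of finite index is.

\begin{lem}\label{curve}
Assume that $\dim S>0$, and let $\LL$ be a local system on $S$. After a finite extension of $K$, there are a curve $Y\setminus Z$ as in \S\ref{sec-proket} and a morphism $f:Y\setminus Z\to S$ such that
\begin{itemize}
\item the image of $\pi_1((Y\setminus Z)(\mathbb{C}))$ in $\pi_1(S(\mathbb{C}))$ has finite index;
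\item $f^*\LL$ has unipotent geometric monodromy at the points of $Z$.
\end{itemize}
\end{lem}
\begin{proof}
By the Lefschetz theorem for smooth quasi-projective varieties (\cite[Part II, \S5.1]{GM}), the fundamental group of a general one-dimensional linear section of an affine open subset of $S$ surjects onto that of $S$. Choose a lattice in $\LL$. Replace this curve by a connected finite \'etale covering on which the lattice is trivial modulo $p^2$, and replace $K$ by the field of constants. The first condition then holds.

The second one follows from Grothendieck's argument. Let $\gamma$ be the image of a generator of the geometric inertia group $\widehat{\Z}(1)$ at a puncture. As $\gamma\equiv1$ modulo $p^2$, we have $\gamma=\exp(\log\gamma)$. The matrix $\log\gamma$ is conjugate to $\chi_p(g)\log\gamma$ for all $g$ in an open subgroup of $G_K$, where $\chi_p$ is the $p$-adic cyclotomic character. Since $\chi_p$ has infinite image, $\log\gamma$ is nilpotent.
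\end{proof}

\begin{thm}\label{comparison}
Let $\LL$ be a de Rham local system on $S$, and let $x\in S(\Kb)$.
\begin{enumerate}
\item $V(\LL)$ is semisimple if and only if $M(\LL)$ is semisimple.
\item $V(\LL)$ is irreducible if and only if $M(\LL)$ is irreducible.
\item Assume that $V(\LL)$ is semisimple. Let $G_{\mathrm{et}}\subset\GL(V(\LL))$ be the Zariski closure of the image of $\pi_1(S_{\Kb})$, and let $G_{\mathrm{dR}}\subset\GL(M(\LL)_x)$ be the differential Galois group. Then $c_x$ identifies $G_{\mathrm{et}}\otimes\BdR$ with $G_{\mathrm{dR}}\otimes\BdR$.
\end{enumerate}
\end{thm}
\begin{proof}
There is nothing to prove if $\dim S=0$. Write $V=V(\LL)$ and $M=M(\LL)$. By Lemma \ref{invariants}, the finite-dimensional $\Kb$-algebras $\End(V)$ and $\End(M)$ become isomorphic over $\BdR$. Since $\Kb$ is algebraically closed, it follows that
\begin{equation}\label{end}
\End(V)\cong\End(M).
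\end{equation}

Assume that $V$ is semisimple, and choose $f$ as in Lemma \ref{curve}. Then $V(f^*\LL)$ is semisimple, and $M$ is semisimple as soon as $f^*M=M(f^*\LL)$ is. We may therefore assume that we are in the situation of \S\ref{sec-higgs}. Let $\ell$ be the length of $V$. The identity of $V$ is a sum of $\ell$ nonzero orthogonal idempotents. By \eqref{end}, $M$ is a direct sum of $\ell$ nonzero subconnections. On the other hand, Corollary \ref{length} gives $\length(M)\leq\ell$. So each of these summands is irreducible, and $M$ is semisimple.

Conversely, let $S$ be arbitrary again and assume that $M$ is semisimple. As $\pi_1(S_{\Kb})$ is normal in $\pi_1(S)$, the socle of $V$ is stable under $\pi_1(S)$. After enlarging $E$, it has the form $V(\LL_1)$ for a local system $\LL_1\subset\LL$. The restriction map
\[
\Hom(M,M(\LL_1))\longrightarrow\End(M(\LL_1))
\]
is surjective. By Lemma \ref{invariants}, so is $\Hom(V,V(\LL_1))\to\End(V(\LL_1))$. Hence the socle is a direct summand of $V$. A complement has zero socle and therefore vanishes. This proves (1).

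An object on either side is irreducible if and only if it is semisimple with endomorphism algebra $\Kb$. So (2) follows from (1) and \eqref{end}.

In (3), both groups have a faithful semisimple representation, by (1), so both are reductive. A reductive subgroup of a general linear group is the pointwise stabilizer of its invariants in the mixed tensor powers of the standard representation (\cite[Prop.\ 3.1]{Del-hodge}). For $G_{\mathrm{et}}$ these are the invariants of $\pi_1(S_{\Kb})$, and for $G_{\mathrm{dR}}$ they are the horizontal sections. They correspond under $c_x$, by Lemma \ref{invariants} applied to the local systems $\LL^{\otimes a}\otimes(\LL^\vee)^{\otimes b}$.
\end{proof}

\begin{cor}\label{ss}
Let $\LL$ and $\LL'$ be de Rham local systems on $S$. Then $V(\LL)^{\sss}\cong V(\LL')^{\sss}$ if and only if $M(\LL)^{\sss}\cong M(\LL')^{\sss}$.
\end{cor}
\begin{proof}
The socle filtration of $V(\LL)$ comes from a filtration of $\LL$. Let $\LL_0$ be the associated graded local system, so that $V(\LL_0)=V(\LL)^{\sss}$. By Theorem \ref{comparison}, $M(\LL_0)$ is semisimple. Since $M$ is exact, we get $M(\LL_0)\cong M(\LL)^{\sss}$. We may thus assume that $V(\LL)$, $V(\LL')$, $M(\LL)$ and $M(\LL')$ are all semisimple.

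Let $P$ and $P'$ be semisimple objects on either side, in which the irreducible objects occur with multiplicities $m_i$ and $m_i'$. Then
\[
\sum_i(m_i-m_i')^2=\dim\End(P)+\dim\End(P')-2\dim\Hom(P,P').
\]
By Lemma \ref{invariants}, the right hand side is the same for the pair $(V(\LL),V(\LL'))$ as for the pair $(M(\LL),M(\LL'))$. It vanishes exactly when the two objects are isomorphic.
\end{proof}

\subsection{The case of bad reduction}\label{sec-bad}
We end by explaining why Theorem \ref{main} needs its hypotheses. The examples come from the uniformization of the Tate curve, and we claim no originality for them.

\begin{prop}
\begin{enumerate}
\item A Tate curve over $K$ carries infinitely many geometrically non-isomorphic local systems of rank $1$ whose stalks at all closed points are crystalline.
\item For a suitable $K$ and a suitable $r$, the curve $\mathbb{P}^1_K\setminus\{0,1,\infty\}$ carries infinitely many de Rham local systems $\LL$ of rank $r$ for which the $V(\LL)^{\sss}$ are pairwise non-isomorphic.
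\end{enumerate}
\end{prop}
\begin{proof}
Let $T=\mathbb{G}_m/t^{\Z}$ be a Tate curve. The isogenies $\mathbb{G}_m/t^{n\Z}\to T$ are geometrically connected $\Z/n$-torsors. They are surjective on $K'$-points for every finite extension $K'/K$. So they define a homomorphism $\pi_1(T)\to\widehat{\Z}$ which is surjective on $\pi_1(T_{\Kb})$ and trivial on the decomposition groups of all closed points. Sending $1\in\widehat{\Z}$ to $a\in\Z_p^\times$ gives a local system $\LL_a$ with trivial stalks. The $V(\LL_a)$ are pairwise non-isomorphic, which proves (1).

For (2), take $T$ with $j$-invariant $1/p$. By Belyi's theorem, after a finite extension of $K$ there are a dense open subset $T^\circ\subset T$ and a finite \'etale map $\beta:T^\circ\to\mathbb{P}^1_K\setminus\{0,1,\infty\}$. Let $r$ be its degree. The Galois actions on the stalks of $\beta_*\LL_a$ have finite image, so $\beta_*\LL_a$ is de Rham by Theorem \ref{RH}(1). Moreover, $\LL_a|_{T^\circ}$ is a quotient of $\beta^*\beta_*\LL_a$. Each isomorphism class $V(\beta_*\LL_a)^{\sss}$ therefore occurs for at most $r$ values of $a$.
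\end{proof}

\end{document}
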